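\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,enumitem}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\co}{\mathcal{O}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cy}{\mathcal{Y}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cpb}{\overline{\mathcal{P}}}
\newcommand{\pb}{\overline{P}}
\newcommand{\xx}{\mathcal{X}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\ggl}{\mathfrak{gl}}
\newcommand{\ba}{\mathbf{A}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\bc}{\mathbf{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\Res}{Res}
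\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\title{\bf An integral form of the geometric fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an integral Gysin morphism between the affine Springer fibers of $\mathrm{GL}_d$ and of a Levi subgroup, in any characteristic. We prove that it has an inverse up to an explicit factor $\Delta$, and that this factor is optimal. Inverting $\Delta$ gives the geometric fundamental lemma of Kottwitz for every character. We also bound the kernel and the cokernel for elements which are neither regular nor semisimple.
\end{abstract}

\section{The main theorems}

Let $k$ be an algebraically closed field of any characteristic, and put $F=k(\!(\ep)\!)$, $\co=k[\![\ep]\!]$. Let $\gamma=\diag(\gamma_i)_{i\in I}\in\ggl_d(\co)$, where the blocks $\gamma_i\in\ggl_{d_i}(\co)$ have irreducible and pairwise distinct characteristic polynomials $P_i(x)$, not necessarily separable. Every regular semisimple element of $\ggl_d(\co)$ is conjugate to one of this form.

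The \emph{affine Springer fiber} $\xx_\gamma$ is the reduced scheme of lattices $L\subset F^d$ with $\gamma L\subset L$. Following \cite{L2}, choose a uniformizer $t_i$ in each field $E_i=F[\gamma_i]$ and put $\Lambda=\prod_i t_i^{\bz}$. This group acts freely on $\xx_\gamma$. The quotient $Z_\gamma=\Lambda\backslash\xx_\gamma$ is proper and irreducible, of dimension $\delta=\dim_k\big(\prod_i\co_{E_i}\big/\co[\gamma]\big)$.

Fix a partition $I=J_1\sqcup\dots\sqcup J_l$, put $\gamma_{J_a}=\diag(\gamma_i)_{i\in J_a}$, and write $i\prec j$ if $i\in J_a$, $j\in J_b$ and $a<b$. The direct sum of lattices embeds
$$
Z_{J_\bullet}=Z_{\gamma_{J_1}}\times\dots\times Z_{\gamma_{J_l}}
$$
into $Z_\gamma$, with codimension $r=\sum_{i\prec j}r_{ij}$, where $r_{ij}=\dim_k\co[x]/(P_i,P_j)$. Put
$$
\Delta=\prod_{i\prec j}(1-t_i/t_j)^{r_{ij}}\in\bz[\Lambda].
$$

A character $\kappa:\Lambda\to R^\times$, with values in a commutative ring $R$, gives a rank one local system $\cl$ of $R$-modules on $Z_\gamma$. We allow three kinds of coefficients:
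\begin{enumerate}[nosep,label=(\alph*)]
\item $R$ is killed by an integer $n$ invertible in $k$;
\item $R$ is a finite extension of $\bq_\ell$ or its ring of integers, $\ell$ is invertible in $k$, and the values of $\kappa$ are $\ell$-adic units;
\item $k=\bc$, the ring $R$ is arbitrary, and we use the classical topology.
\end{enumerate}
No relation between $\kappa$ and $J_\bullet$ is assumed.

\begin{thm}[Integral geometric fundamental lemma]\label{main}
There is a canonical morphism in the derived category of $R$-modules
$$
\Gys:R\Gamma(Z_{J_\bullet},\cl)(-r)[-2r]\longrightarrow R\Gamma(Z_\gamma,\cl),
$$
compatible with change of rings, with the following properties.
\begin{enumerate}[nosep,label=\textup{(\roman*)}]
\item There is a morphism $\sigma$ in the opposite direction such that $\sigma\circ\Gys$ and $\Gys\circ\,\sigma$ are both the multiplication by $\kappa(\Delta)$.
\item The module $H^{2\delta}(Z_\gamma,\cl)$ is free of rank one, and the image of $\Gys$ in it is $\kappa(\Delta)H^{2\delta}(Z_\gamma,\cl)$.
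\end{enumerate}
Thus the factor in \textup{(i)} can only be replaced by its multiples, and $\Gys$ is an isomorphism if and only if $\kappa(\Delta)$ is a unit.
\end{thm}

Suppose that $\kappa(t_i)$ has a constant value $\kappa_a$ for $i\in J_a$. Then $\cl$ is constant on $Z_{J_\bullet}$, and we obtain:

\begin{cor}\label{kottwitz}
If the differences $\kappa_a-\kappa_b$, $a\neq b$, are units of $R$, then $\Gys$ is an isomorphism
$$
H^{\bullet-2r}(Z_{\gamma_{J_1}}\times\dots\times Z_{\gamma_{J_l}},R)(-r)\xrightarrow{\ \sim\ }H^\bullet(Z_\gamma,\cl).
$$
\end{cor}

The construction of $\Gys$ is local and involves no auxiliary choice, so it commutes with Frobenius when the data are defined over a finite field. The opposite extreme to Corollary \ref{kottwitz} is $k=\bc$, $R=\bz[\Lambda]$, with $\kappa$ tautological. Then $R\Gamma(Z_\gamma,\cl)$ is dual to the chain complex of $\xx_\gamma$, and the theorem gives a map $H_\bullet(\xx_\gamma,\bz)\to H_{\bullet-2r}(\prod_a\xx_{\gamma_{J_a}},\bz)$ with an inverse up to $\Delta$.

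Since the bound depends only on the $r_{ij}$, it survives when $\gamma$ degenerates. An arbitrary element of $\ggl_d(\co)$ is conjugate to $\gamma=\diag(\gamma_i)_{i\in I}$, where $\gamma_i$ is the companion matrix of a power $P_i=\pi_i^{m_i}$ of an irreducible polynomial. Let $h_i\in F[x]$, $\deg h_i<\deg\pi_i$, represent a uniformizer of $F[x]/(\pi_i)$. Put
$$
t_i=h_i(\gamma_i),\qquad \tau_{ij}=t_i^{\,m_j/\gcd(m_i,m_j)}\,t_j^{-m_i/\gcd(m_i,m_j)}.
$$
Thus $\tau_{ij}=t_i/t_j$ if $\gamma$ is semisimple. The ind-scheme $\xx_\gamma$ may now have infinite dimension. By its cohomology we mean the inverse limit over its projective subvarieties.

\begin{thm}\label{singular}
Let $\gamma$ be arbitrary, and let $I=J_1\sqcup J_2$ be such that $\gamma_{J_1}$ and $\gamma_{J_2}$ have no common eigenvalue. Let $A$ be $\bz/n$ or $\bz_\ell$, with $n$ or $\ell$ invertible in $k$. There is a canonical homomorphism
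$$
\Gys:H^{\bullet-2r}(\xx_{\gamma_{J_1}}\times\xx_{\gamma_{J_2}},A)(-r)\longrightarrow H^\bullet(\xx_\gamma,A),
$$
equivariant under the centralizer of $\gamma$, whose kernel and cokernel are killed by $\Delta=\prod_{i\prec j}(1-\tau_{ij})^{r_{ij}}$.
\end{thm}

For $l=2$, $\kappa=\pm1$ and $R=\bq_\ell$, Corollary \ref{kottwitz} is the conjecture of Kottwitz. Laumon \cite{L2} deduced it from the purity hypothesis, and remarked that it amounts to a Gysin isomorphism between singular varieties. Chen \cite{C2} proved it unconditionally in large characteristic, using his decomposition theorem \cite{C1}. For this character $\kappa(\Delta)=2^r$. So the isomorphism holds over $\bz_\ell$ for odd $\ell$, and over $\bz_2$ the morphism $\Gys$ has an inverse up to exactly $2^r$.

Goresky, Kottwitz and MacPherson \cite{GKM} compared complex homology groups after inverting the elements $1-\alpha^\vee$, for split elements of general groups and under the purity hypothesis. Global comparisons, with coefficients of characteristic zero, are due to Ng\^o \cite{N}, Yun \cite{Y} and Maulik--Shen \cite{MS}. In all these results the factor $\Delta$ is invertible. Theorem \ref{main} gives the optimal comparison before it is inverted. On the other hand, we treat only $\mathrm{GL}_d$ and local fields of equal characteristic.

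The proof uses neither weights nor the decomposition theorem. We identify the cone of $\Gys$ with the cohomology of a Milnor fiber. A convolution product then shows that an element of $R$ kills this cone as soon as it kills one class of top degree, and that class is computed on a curve with nodes. Several ingredients have precedents. The passage to compactified Jacobians and the deformation to nodes are Laumon's \cite{L1,L2}. The class defining $\Gys$ is a version of the localized Euler class of an isotropic section \cite{PV,OT}. Vanishing cycles were applied to endoscopy, for a different function, in \cite{MS}, and closures of graphs in \cite{Y}. Convolution on compactified Jacobians appears, with rational coefficients, in \cite{MSY,BMSY}. The form of (i) was suggested by the splitting maps in the link homology of Gorsky--Hogancamp \cite{GH}.

\section{Proof of the theorems}

For general $l$ we define $\Gys$ by splitting off $J_1,J_2,\dots$ in turn and composing. By the K\"unneth formula, (i) and (ii) then follow from the case $l=2$. If $l=2$ and $r=0$, then $Z_{J_\bullet}=Z_\gamma$ and $\Gys$ is the identity. So we assume $l=2$ and $r\geq1$. We write $P_{J_a}=\prod_{i\in J_a}P_i$ and $P=P_{J_1}P_{J_2}$. Let $A=\bz/n$ with $n$ invertible in $k$. For a function $\phi$ on a $k$-scheme, $\Psi_\phi$ denotes the complex of nearby cycles of $A$ on $\phi^{-1}(0)$.

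\paragraph{The class of an isotropic normal cone.}
Let $Y\subset T$ be a closed subscheme, with ideal $\ci$, of a locally noetherian $k$-scheme or algebraic space. An \emph{isotropic structure} on $(T,Y)$ consists of
\begin{itemize}[nosep]
\item vector bundles $N^+,N^-$ of rank $r$ on $Y$ with a perfect pairing $q$, regarded as a function on $N=N^+\oplus N^-$;
\item a surjection $N^\vee\to\ci/\ci^2$ which embeds the normal cone of $Y$ into $Q=q^{-1}(0)$.
\end{itemize}
It pulls back along any morphism $T_1\to T$, with $Y_1=Y\times_TT_1$. We attach to it a class
$$
\vartheta_T\in H^{2r}_Y(T,A(r))=\Hom\big(A_Y(-r)[-2r],A_T\big).
$$

First let $T=Q$. The vanishing cycles of $q$ are supported on the zero section, where they are the reduced cohomology of the affine quadric $\{q=1\}$ (SGA 7, XV, \S2.2; this includes characteristic $2$, since the rank is even). The projection $u$ to $N^+$ makes this quadric an affine bundle over $N^+\setminus 0$. As $\{q\neq0\}\subset\{u\neq0\}$, the Thom class of $\{u=0\}\subset N$ maps to the fiber of $A_Q\to\Psi_q$, and by the above it generates this fiber along $Y$. We get a distinguished triangle
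\begin{equation}\label{model}
A_Y(-r)[-2r]\xrightarrow{\ \vartheta_Q\ }A_Q\longrightarrow\Psi_q\longrightarrow,
\end{equation}
and the restriction of $\vartheta_Q$ to $N^+$ is the Thom class. More generally:
\begin{itemize}
\item[$(*)$] Let $q=\sum_{a=1}^ru_av_a$ in some basis of $N$, and let $S\subset\{1,\dots,r\}$. The restriction of $\vartheta_Q$ to $\{u_a=0\ (a\in S),\ v_a=0\ (a\notin S)\}$ is $(-1)^{|S|}$ times the Thom class, up to a unit independent of $S$.
\end{itemize}
Indeed, another choice of $N^\pm$ changes $\vartheta_Q$ by a unit. The exchange of $u_1$ and $v_1$ acts by $-1$ on $H^{2r-1}(\{q=1\})$, because this group is the Gysin image of the $H^1$ of
$$
\{q=1,\ u_2=\dots=u_r=0\}=\mathbf{G}_m\times\ba^{r-1},
$$
on which the exchange inverts $\mathbf{G}_m$. The same holds for the other indices, whence $(*)$.

For general $T$, let $\widetilde T$ be the blow-up of $Y$ and $E$ the exceptional divisor. Proper base change gives a homotopy fiber product
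\begin{equation}\label{blowup}
R\Gamma_Y(T)=R\Gamma_E(\widetilde T)\times_{R\Gamma(E)}R\Gamma(Y).
\end{equation}
For $T=Q$ the blow-up is the line bundle $\co(-1)$ over $\bp(Q)$, so the first factor is $R\Gamma(\bp(Q))(-1)[-2]$. In general $E\subset\bp(Q)$ and $\co(E)|_E=\co(-1)$. Restriction to $E$, followed by the product with the class of the Cartier divisor $E$, therefore maps the fiber product (\ref{blowup}) for $Q$ to the one for $T$. Let $\vartheta_T$ be the image of $\vartheta_Q$.

Under a morphism $T_1\to T$ the divisor $E$ pulls back to the exceptional divisor of $\widetilde T_1$. Hence \emph{$\vartheta$ commutes with arbitrary pull-back}. It is compatible with change of $n$, and over $\bc$ the same construction works with $A=\bz$. From now on we omit Tate twists.

\begin{lem}\label{morse}
Let $W$ be a noetherian $k$-scheme and $Y\subset W$ a closed subscheme with ideal $\ci$. Let $(N,q)$ be as above, with a surjection $N^\vee\to\ci/\ci^2$. Let $\phi$ be a global section of $\ci^2$ with initial form $q$, and $T=\phi^{-1}(0)$. Suppose that every closed point $w$ of $T$ is $k$-rational, that $W$ is regular at $w$, and that either $Y$ is regular of codimension $2r$ at $w$, or $w\notin Y$ and $d\phi(w)\neq0$. Then there is a distinguished triangle
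$$
A_Y[-2r]\xrightarrow{\ \vartheta_T\ }A_T\longrightarrow\Psi_\phi\longrightarrow.
$$
\end{lem}

\begin{proof}
On the henselization of $W$ at a closed point of $Y$, write $\phi$ as a quadratic form in $2r$ generators of $\ci$. This form is nondegenerate, hence split, so $\phi=\sum u_av_a$ for suitable generators. They are part of a regular system of parameters. Thus $(u,v)$ is a regular morphism to $\ba^{2r}$, that is, flat with geometrically regular fibers; this can be checked after completion. At the other closed points of $T$, the morphism $\phi$ itself is regular. By Popescu's theorem \cite{P}, a regular homomorphism of noetherian rings is a filtered colimit of smooth ones. So the smooth base change theorem applies to these morphisms.

Let $\mathcal W\to\ba^1$ be the deformation of $W$ to the normal bundle $N$ of $Y$, with parameter $s$. Let $\mathcal T$ be the zero locus of $\phi/s^2$. The embedding $i:Y\times\ba^1\to\mathcal T$ has an isotropic structure, whose fibers at $s=1$ and $s=0$ are those of $T$ and $Q$. Over the henselization at a closed point of $Y$, the morphism $(u/s,v/s,s):\mathcal W\to\ba^{2r}\times\ba^1$ is regular.

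It follows that the fiber $\mathcal F$ of $A\to\Psi_{\phi/s^2}$ is supported on $Y\times\ba^1$, that $\mathcal F$ and $i^!A$ are pulled back from $Y$, and that their formation commutes with restriction to $s=0$ and $s=1$. Pull-back from $Y$ to $Y\times\ba^1$ is fully faithful. So the diagram
$$
\mathcal F\longrightarrow i^!A\xleftarrow{\ \vartheta_{\mathcal T}\ }A[-2r]
$$
has isomorphic restrictions to $s=0$ and $s=1$. By (\ref{model}), its two arrows are isomorphic over $i^!A$ at $s=0$. The same then holds at $s=1$.
\end{proof}

\paragraph{The Gysin morphism.}
Let $T$ be locally of finite type over $k$. Consider triples $(L,\theta,e)$, where $L$ is a locally free $\co_T[\![\ep]\!]$-module of rank $d$, $\theta$ is an endomorphism of $L$, and $e$ is an idempotent of $L[1/\ep]$ commuting with $\theta$. We require that, at each geometric point, the resultant of the characteristic polynomials of $\theta$ on the image and on the kernel of $e$ has valuation $r$. Put
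$$
\phi=\Res\tr(e\theta)\in\Gamma(T,\co_T),
$$
where $\Res$ is the coefficient of $\ep^{-1}$. Let $\ci$ be the ideal generated by the polar coefficients of $e$, and $Y\subset T$ its zero scheme.

Over $Y$ we have $L=L_1\oplus L_2$ with $L_1=eL$. Let $N^+$ and $N^-$ be the cokernels of $\ad\theta$ on $\Hom(L_2,L_1)$ and on $\Hom(L_1,L_2)$. On these two modules the determinant of $\ad\theta$ is the resultant, up to sign. So $\ad\theta$ is invertible after inverting $\ep$, and $N^\pm$ are vector bundles of rank $r$. The two lattices are each other's annihilators for $\Res\tr$, and $\ad\theta$ is skew. Therefore
$$
q(U,V)=\Res\tr\big((\ad\theta)^{-1}(U)\,V\big)
$$
is a perfect pairing between $N^+$ and $N^-$.

\begin{lem}\label{hessian}
There is a canonical surjection $N^\vee\to\ci/\ci^2$, compatible with pull-back. The function $\phi$ lies in $\ci^2$ and has initial form $q$.
\end{lem}

\begin{proof}
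Locally, lift the decomposition $L=L_1\oplus L_2$ from $Y$ to $T$. The relations $e^2=e$ and $[\theta,e]=0$ give, modulo $\ci^3$,
$$
\theta=\begin{pmatrix}\theta_1&U\\V&\theta_2\end{pmatrix},\quad
e\equiv\begin{pmatrix}1-ab&a\\b&ba\end{pmatrix},\quad
U\equiv\theta_1a-a\theta_2,\quad V\equiv b\theta_1-\theta_2b,
$$
where $a,b,U,V$ have coefficients in $\ci$. The class of $(U,V)$ is a section of $N\otimes\ci/\ci^2$. It does not depend on the lift, since modulo $\ci^2$ another lift changes $(U,V)$ by an element in the image of $\ad\theta$. The map $(\ad\theta)^{-1}$ sends this section to the polar parts of $a$ and $-b$, whose coefficients generate $\ci/\ci^2$. This gives the surjection. Finally,
$$
\tr(e\theta)\equiv\tr\theta_1+\tr(aV)+\tr\big(b(U-\theta_1a+a\theta_2)\big)\equiv\tr\theta_1+\tr(aV)\pmod{\ci^3},
$$
and $\tr\theta_1$ has no residue.
\end{proof}

When $\phi=0$, the lemma gives an isotropic structure on $(T,Y)$. This applies to $\xx_\gamma$, with $L$ the tautological lattice, $\theta=\gamma$, and $e$ the projection onto the blocks in $J_1$, because $\tr\gamma_{J_1}\in\co$. Here $Y_{\rm red}=\xx_{\gamma_{J_1}}\times\xx_{\gamma_{J_2}}$. The triple is equivariant under the centralizer of $\gamma$, so the structure descends to $Z_\gamma$. We define
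$$
\Gys=R\Gamma(Z_\gamma,\vartheta\otimes\cl).
$$
In the setting of Theorem \ref{singular}, we apply the construction to each projective subvariety of $\xx_\gamma$ and pass to the limit. The resulting map is equivariant because $\vartheta$ commutes with pull-back.

\paragraph{The spectral curve.}
Until further notice, $R$ is a finite ring of kind (a). We recall the construction of Laumon \cite[\S2]{L1}. Let $\zeta$ be the coordinate on $\bp^1$, and identify the rings $\co_{E_i}$ with the completed local rings at distinct points $c_i\neq\infty$. Pinch $\bp^1$ into an integral curve $C$ whose completion along the image $\Sigma$ of the $c_i$ is $\co[\gamma]=\co[x]/(P)$, and which is smooth elsewhere. It has arithmetic genus $\delta$.

Let $\xx^0_\gamma$ be the scheme of lattices of index $0$ with respect to $\co[\gamma]$, and $\Lambda^0\subset\Lambda$ the subgroup generated by the $t_i/t_j$, so that $Z_\gamma=\Lambda^0\backslash\xx_\gamma^0$. Gluing a lattice to the trivial bundle on $C\setminus\Sigma$ gives a morphism
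\begin{equation}\label{homeo}
\Lambda^0\backslash\xx_\gamma^0\longrightarrow\pb
\end{equation}
to the compactified Jacobian of $C$, provided that we let $t_i/t_j$ act through $(\zeta-c_i)/(\zeta-c_j)$. This morphism is proper and bijective on geometric points, so it is a universal homeomorphism.

The change of action is harmless. An element of a basis of $\Lambda^0$ acts through two elements $\lambda,\lambda'\in\prod E_i^\times$ with the same valuations. Then $(1-s)\lambda+s\lambda'$ has these valuations for all $s$ in an open set $H\subset\ba^1$ containing $0$ and $1$. The resulting quotient of $\xx^0_\gamma\times H$ is proper over $H$ and carries an isotropic structure. The source and target of $\vartheta\otimes\cl$ are \'etale locally pulled back from $\xx_\gamma^0$, so their direct images on $H$ are locally constant. Hence the Gysin morphisms at $s=0$ and $s=1$ are isomorphic.

Let $\cc_0\to\cb_0$ be an algebraization of the miniversal deformation of $C$. Let $\cp_0\subset\cpb_0$ be its Jacobian and compactified Jacobian. We replace $\cb_0$ by a small connected \'etale neighborhood of the origin. Then $\cpb_0$ is smooth over $k$, and it is projective and flat over $\cb_0$ with geometrically integral fibers of dimension $\delta$; see \cite{FGS}, and \cite[Theorems A and C]{MRV} for arbitrary characteristic. We may also assume that $\infty$ extends to a section. Since $R$ is finite, we may assume that $\cl$ extends to $\cpb_0$ and is trivialized along the zero section.

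We shall use a more explicit base. The ideal $(P,\partial_xP,\partial_\ep P)$ contains a power $\ep^c$, because $P$ is reduced and $k$ is perfect. Put
$$
G_i=P_i+a_i+b_i\ep+b'_ix,\qquad G=\prod_{i\in I}G_i+\sum_{\substack{0\le m<c+r\\ 0\le j<d}}g_{mj}\,\ep^mx^j,
$$
where the term $b_i'x$ is omitted if $d_i=1$. Let $\cb$ be the spectrum of the ring of power series over $k$ in the variables $a_i,b_i,b_i',g_{mj}$. Let $\cs\subset\cb$ be the locus where all $g_{mj}$ vanish. There is no obstruction to extending a deformation of the singularities of a reduced curve to the whole curve. So there is a morphism $\cb\to\cb_0$ such that the induced family $\cc\to\cb$ has completion $\co(\cb)[\![\ep]\!][x]/(G)$ along $\Sigma$. Put $\cpb=\cpb_0\times_{\cb_0}\cb$.

On each infinitesimal neighborhood of $\pb$ in $\cpb$, let $L$ be the completion of the universal sheaf along $\Sigma$, and $\theta$ the multiplication by $x$. The characteristic polynomial of $\theta$ is $G$, since the sheaf is invertible away from $\Sigma$. After inverting $\ep$, the factorization $P=P_{J_1}P_{J_2}$ lifts uniquely to a factorization of $G$, and this defines an idempotent $e$. The function $\Res\tr(e\theta)$ is the residue of the sum of the roots of the first factor. So it comes from the base and vanishes over $\cs$.

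By Lemma \ref{hessian} and Grothendieck's existence theorem, we obtain a function $\phi$ on $\cb$ vanishing on $\cs$, a closed subscheme $\cy\subset\cpb$ with ideal $\ci$, bundles $N^\pm$ on $\cy$, and a surjection $N^\vee\to\ci/\ci^2$, such that $\phi\in\ci^2$ has initial form $q$. The pull-back of this structure along (\ref{homeo}) is the one which defines $\Gys$. We may therefore compute $\Gys$ on $\pb$.

\begin{lem}\label{family}
The data $(\cpb,\cy,\phi)$ satisfy the hypotheses of Lemma \ref{morse}.
\end{lem}

\begin{proof}
A closed point $w$ of $\cpb$ lies in $\pb$. Let $\theta\in\ggl_d(\co)$ be its matrix in a basis of $L$. Up to sign, the differential of the characteristic polynomial at $\theta$ is
$$
\ggl_d(\co)\to\co[x]_{<d}=\co[x]/(P),\qquad \eta\mapsto\tr\big(\adj(x-\theta)\,\eta\big).
$$
Its image is an ideal, because $x\adj(x-\theta)\equiv\adj(x-\theta)\theta$ modulo $P$. The image contains $\partial_xP$ and $\partial_\ep P$, hence $\ep^c$. So any first order variation of $P$ is the sum of a variation of the $g_{mj}$ and of one coming from $\ep^r\ggl_d(\co)$.

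Now take a point of $\cpb$ centered at $w$, with values in an Artin ring, and a small extension of that ring. Choose any lift $\theta'$ of its matrix. By the above, after changing $\theta'$ by a multiple of $\ep^r$ we can lift the point of $\cb$ so that $\det(x-\theta')=G$. Then $\theta'$ defines a flat lift of the completion of the sheaf along $\Sigma$. The sheaf is invertible on the affine curve $C\setminus\Sigma$ and on the punctured formal neighborhood of $\Sigma$. Its restriction to the former and the gluing datum on the latter therefore lift as well, and the point of $\cpb$ lifts. We conclude that $\cpb$ is regular at $w$, and that every variation $\eta$ of $\theta$ is realized modulo $\ep^r$ by a tangent vector at $w$.

Since $\ep^r\in(P_{J_1},P_{J_2})$, the matrix $\ep^re$ is integral. A first order variation of $e$ exchanges the kernel and the image of $e$, while $\theta$ preserves them. Hence $d\phi(\eta)=\Res\tr(e\eta)$, and this depends only on $\eta$ modulo $\ep^r$. If $w\notin\cy$, then $e$ has a pole, so $d\phi(w)\neq0$.

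If $w\in\cy$, the differentials of the $2r$ local generators of $\ci$ send $\eta$ to the class of its off-diagonal blocks in $N_w$. This space is killed by $\ep^r$, so the tangent space at $w$ surjects onto it. Thus $\cy$ is regular of codimension $2r$ at $w$.
\end{proof}

\paragraph{The top degree.}
Let $\be\in H^{2\delta}(\cpb_0,\cl)$ be the class of the zero section. We use the same letter for its pull-backs. Let $\mu:\cp_0\times_{\cb_0}\cpb_0\to\cpb_0$ be the action. The local system $\mu^*\cl\otimes p_2^*\cl^{-1}$ is trivial on the fibers of $p_1$ over the zero section. The morphism $p_1$ is proper and flat with geometrically integral fibers, so by the homotopy exact sequence (SGA 1, X, 1.4) this local system comes from $\cp_0$. Restricting to the zero section of the second factor, we get an isomorphism
\begin{equation}\label{mult}
\mu^*\cl\cong p_1^*\cl\otimes p_2^*\cl .
\end{equation}
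We normalize it to be the identity over the zero section of the first factor.

\begin{lem}\label{top}
The module $H^{2\delta}(\pb,\cl)$ is free with basis $\be$, and the image of $\Gys$ in it is generated by $\kappa(\Delta)\be$.
\end{lem}

\begin{proof}
We work over $\cs$, where $\phi=0$, so that $\vartheta$ is defined on $(\cpb_\cs,\cy_\cs)$. Let $\xi$ be a geometric generic point of $\cs$, and put $G_{J_a}=\prod_{i\in J_a}G_i$.

\emph{Step 1: the nodes.} The equations $G_{J_1}=G_{J_2}=0$ define a closed subscheme $D\subset\cc_\cs$, finite and flat of degree $r$ over $\cs$. For $i\prec j$ with $r_{ij}>0$, the subscheme $G_i=G_j=0$ is finite and flat of degree $r_{ij}$. Eliminating $a_i$ and $a_j$ shows that its ring is a ring of power series. In this ring, $G_m\neq0$ for $m\neq i,j$, since $a_m$ is one of the variables. The Jacobian of $(G_i,G_j)$ with respect to $(\ep,x)$ is also nonzero, since the coefficient of $b_i$ in it is $\partial_xG_j\ne0$. Hence $D_\xi$ consists of $r$ distinct nodes of $\cc_\xi$, of which $r_{ij}$ lie on $G_i=G_j=0$. We say that these have type $(i,j)$.

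\emph{Step 2: reduction to $\xi$.} The blow-up $\cc'\to\cc_\cs$ of $D$ separates $G_{J_1}=0$ from $G_{J_2}=0$. It is a flat family of integral curves of arithmetic genus $\delta-r$ with planar singularities. Direct image defines a morphism from its compactified Picard scheme of degree $-r$ to $\cpb_\cs$. This is a proper monomorphism, hence a closed embedding (compare \cite[Lemma 3.1]{B}). Its image is $\cy_\cs$: on each infinitesimal neighborhood of the special fiber, the completion of $\co_{\cc'}$ is generated by $e$ over that of $\co_\cc$.

The ideal $\ci_D$ of $D$ is a line bundle on $\cc'$. So $y=\ci_D(r\infty)$ is a section of $\cy_\cs\to\cs$ lying in the smooth locus. Trivialize $\cl$ along $y$, and let $\be'\in H^{2\delta-2r}(\cy_\cs,\cl)$ be the class of $y$. The special fibers of $\cpb_\cs$ and $\cy_\cs$ are irreducible, so their top cohomology groups are generated by $\be$ and $\be'$. By proper base change,
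$$
\vartheta\cdot\be'=\Delta'\,\be\quad\text{in }H^{2\delta}(\cpb_\cs,\cl)
$$
for some $\Delta'\in R$. It now suffices to show that $\be$ is a basis of $H^{2\delta}(\cpb_\xi,\cl)$, and that in this group $\vartheta\cdot\be'$ is a unit times $\kappa(\Delta)\be$.

\emph{Step 3: the monodromy at the nodes.} Let $\alpha:\cc_\cs\to\cpb_\cs$ be the Abel map $p\mapsto\km_p(\infty)$. On the special fiber, its pull-back to $\bp^1\setminus\infty$ lifts to $\xx_\gamma^0$ by $p\mapsto(\zeta-p)^{-1}\widehat\km_p$. If $c_i$ and $c_j$ lie over the same point of $C$, their images differ by $(\zeta-c_i)/(\zeta-c_j)$. So the values at $c_i$ and $c_j$ of a generator of $\alpha^*\cl$ on $\bp^1$ have ratio $\kappa(t_i/t_j)^{\pm1}$.

The normalization of the total space $\cc_\cs$ separates the regular formal schemes $G_i=0$. Its special fiber is universally homeomorphic to $\bp^1$. It is therefore simply connected, and $\alpha^*\cl$ has a generator $s$ on it. On the completion of $\cc_\cs$ at a point of $\Sigma$, the sheaf $\alpha^*\cl$ is constant, and $s$ is constant on each component $G_i=0$. Consequently, at a node $z\in D_\xi$ of type $(i,j)$, the two values of $s$ have ratio $\kappa(t_i/t_j)^{\pm1}$. Write $\kappa_z$ for the value on $G_i=0$ divided by the value on $G_j=0$.

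In particular, $\alpha^*\cl$ is trivial on the smooth locus $\cc^{\rm sm}_\xi$. By (\ref{mult}), $\cl$ becomes trivial under the sum map $(\cc_\xi^{\rm sm})^m\to\cp_\xi$. For large $m$ this map is surjective on fundamental groups: the map to the symmetric power has a fiber consisting of one point, and the symmetric power is open in a projective bundle over $\cp_\xi$. Hence $\cl$ has a generator $\mathbf s$ on $\cp_\xi$, and so on the normalization of $\cpb_\xi$. It follows that $H^{2\delta}(\cpb_\xi,\cl)=H^{2\delta}_c(\cp_\xi,\cl)$ is free with basis $\be$.

\emph{Step 4: the computation.} The miniversal deformation of the module $\km_z$ at a node is the family $\km_p$, parametrized by the node itself. The locus where it is a module over the normalization is the reduced point $p=z$, as one sees from its first Fitting ideal. The sheaf $y$ is invertible away from $D_\xi$, and its local deformations extend to global ones. So, \'etale locally at $y$,
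$$
\cpb_\xi=\ba^{\delta-r}\times\prod_{z\in D_\xi}\{u_zv_z=0\},\qquad \cy_\xi=\{u=v=0\},
$$
and $(p_z)_z\mapsto\bigotimes_z\alpha(p_z)$ is a transversal slice. The form $q$ is nondegenerate and vanishes on the normal cone, so $q=\sum u_zv_z$ after rescaling the $u_z$.

The $2^r$ branches of $\cpb_\xi$ at $y$ correspond to the choices of a branch of $\cc_\xi$ at each node. Index them by the set $S\subset D_\xi$ of nodes at which the branch $G_{J_2}=0$ is chosen. Let $\mathbf s_S\in\cl_y$ be the value of $\mathbf s$ on the branch $S$. If $p_z$ varies while the other points of the slice are fixed and smooth, the slice restricts to a translate of $\alpha$ by a line bundle. By (\ref{mult}) and Step 3, we get $\mathbf s_S/\mathbf s_{S\cup\{z\}}=\kappa_z$ for $z\notin S$.

Pull $\vartheta\cdot\be'$ back to the normalization of $\cpb_\xi$, which does not change the top cohomology. By $(*)$, up to a common unit, the branch $S$ contributes $(-1)^{|S|}$ times the class of a point, with coefficient $\mathbf s_\emptyset$. Therefore $\Delta'$ is a unit times
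$$
\sum_{S\subset D_\xi}(-1)^{|S|}\,\mathbf s_\emptyset/\mathbf s_S=\prod_{z\in D_\xi}(1-\kappa_z).
$$
By Steps 1 and 3, this is a unit times $\kappa(\Delta)$.
\end{proof}

\paragraph{Convolution.}
Let $K$ be the derived direct image of $\cl$ under $\cpb_0\to\cb_0$. The next lemma passes from the top degree to the whole complex.

\begin{lem}\label{unit}
Let $M\to\cb_0$ be a morphism of schemes and let $a\in R$. If $a\be=0$ in $H^{2\delta}(M,K|_M)$, then the multiplication by $a$ on $K|_M$ is zero in the derived category.
\end{lem}

\begin{proof}
Let $\Gamma$ be the normalization of the closure of the graph of $\mu$ in the triple fiber product of $\cpb_0$ over $\cb_0$, with projections $p_1,p_2,p_3$. The open subset $p_1^{-1}(\cp_0)$ is the graph itself, which is smooth. Since $\Gamma$ is normal, (\ref{mult}) extends to an isomorphism $p_1^*\cl\otimes p_2^*\cl\cong p_3^*\cl$ on $\Gamma$. Since $\cpb_0$ is smooth and $\dim\Gamma=\dim\cpb_0+\delta$, the fundamental class of $\Gamma$ gives a trace morphism $Rp_{3*}p_3^*\cl\to\cl[-2\delta]$. We obtain a morphism on $\cb_0$
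$$
*:K\otimes^L_RK\longrightarrow K[-2\delta],\qquad \beta*\beta'=p_{3*}(p_1^*\beta\cup p_2^*\beta').
$$
The class $p_1^*\be$ is the class of $p_1^{-1}(0)$. This subvariety lies in the smooth open subset above, and $p_2$ and $p_3$ restrict on it to the same isomorphism onto $\cpb_0$. So the composite
$$
K\xrightarrow{\ \be\otimes1\ }K[2\delta]\otimes_R^LK\xrightarrow{\ *\ }K
$$
is the identity. Multiply this identity by $a$ and pull it back to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $R$ is finite. Assertion (ii) is Lemma \ref{top}. The function $\phi$ maps $\cb$ to the henselization of $\ba^1$ at $0$. Let $M$ be the geometric generic fiber of this map. Since $\cb$ is henselian, proper base change gives $R\Gamma(\pb,\cl)=R\Gamma(\cb,K)$ and $R\Gamma(\pb,\Psi_\phi\otimes^L\cl)=R\Gamma(M,K)$. Lemmas \ref{morse} and \ref{family} then give a distinguished triangle
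$$
R\Gamma(Z_{J_\bullet},\cl)[-2r]\xrightarrow{\ \Gys\ }R\Gamma(\cb,K)\longrightarrow R\Gamma(M,K)\longrightarrow,
$$
whose second arrow is the pull-back. By Lemma \ref{top}, the class $\kappa(\Delta)\be$ vanishes on $M$. By Lemma \ref{unit}, the multiplication by $\kappa(\Delta)$ on the cone $\mathcal N$ of $\Gys$ is zero.

The complexes in the theorem are perfect, and their formation commutes with change of rings. For general coefficients it therefore suffices to treat $R=(\bz/n)[\Lambda]$, a ring of $\ell$-adic integers, and, over $\bc$, $R=\bz[\Lambda]$. These rings are noetherian, and their quotients $R/\km^j$ by powers of maximal ideals are finite. Assertion (ii) holds over all these quotients. Top cohomology is cyclic and commutes with change of rings, so (ii) holds over $R$. Likewise, the class of $\kappa(\Delta)\cdot\mathrm{id}$ in the finitely generated module $H^0(\mathcal N^\vee\otimes\mathcal N)$ vanishes in
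$$
H^0(\mathcal N^\vee\otimes\mathcal N)\otimes\widehat R_\km=\varprojlim_jH^0(\mathcal N^\vee\otimes\mathcal N\otimes^LR/\km^j)
$$
for every $\km$. Hence it is zero.

Finally, represent $\Gys$ by a map $g:X\to X'$ of bounded complexes of projective modules, so that $\mathcal N=X'\oplus X[1]$. Write $\kappa(\Delta)=dh+hd$ on $\mathcal N$, and let $\sigma:X'\to X$ be the corresponding component of the homotopy $h$. The components of this equation say that $\sigma$ is a map of complexes, and that $g\sigma$ and $\sigma g$ are homotopic to $\kappa(\Delta)$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{singular}]
Inverse limits of profinite groups are exact, so we may take $A=\bz/n$. Suppose first that the $P_i$ are irreducible and distinct. With $R=A[\Lambda]$ and $\kappa$ tautological, we have
$$
R\Gamma(\xx_\gamma,A)=R\Gamma(Z_\gamma,\cl)\otimes^L_R\mathrm{Map}(\Lambda,A),
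$$
and similarly for $\xx_{\gamma_{J_1}}\times\xx_{\gamma_{J_2}}$. The assertion then follows from Theorem \ref{main}(i).

We reduce the general case to this one. It is convenient to use homology, the Pontryagin dual of cohomology, which is a direct limit over projective subvarieties. Write $\Gys^\vee$ for the dual map. Choose distinct large integers $n_i$ divisible by $m_i$. Let $\widetilde\gamma_i$ be the companion matrix of
$$
\widetilde P_i=\pi_i^{m_i}+s\,\ep^{n_i}h_i,\qquad s\in\ba^1.
$$
The numbers $r_{ij}$, $i\prec j$, are the same for all $s$. Let $k'$ be an algebraic closure of $k(s)$, and normalize valuations by $\mathrm{val}(\ep)=1$. A root $\rho$ of $\widetilde P_i$ is close to a root of $\pi_i$. Hence
$$
\mathrm{val}\,h_i(\rho)=\frac1{\deg\pi_i}=\frac{m_i}{d_i},\qquad \mathrm{val}\,\pi_i(\rho)=\frac{n_i}{m_i}+\frac1{d_i}.
$$
So the $\widetilde P_i$ are irreducible over $k'(\!(\ep)\!)$, and they are distinct. Moreover, $\widetilde t_i=h_i(\widetilde\gamma_i)$ is a unit times the $m_i$-th power of a uniformizer $t_i'$. Units act trivially on homology, since they act through connected algebraic groups. Define $\widetilde\tau_{ij}$ and $\widetilde\Delta$ from the $\widetilde t_i$ by the same formulas as $\tau_{ij}$ and $\Delta$. Then $\widetilde\tau_{ij}$ acts as a power of $t_i'/t_j'$. By the first case, applied over $k'$, the element $\widetilde\Delta$ kills the kernel and the cokernel of $\Gys^\vee$ for $\xx_{\widetilde\gamma}$.

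The lattices stable under $\widetilde\gamma$ form an ind-projective family over $\ba^1$, which carries a triple $(L,\widetilde\gamma,e)$ with $\phi=0$. So the specialization map
$$
\mathrm{sp}:H_\bullet(\xx_{\widetilde\gamma})\to H_\bullet(\xx_\gamma)
$$
from the geometric generic fiber to the fiber at $s=0$, and its analogue for the Levi subgroup, commute with $\Gys^\vee$.

Let $T\subset\xx_\gamma$ be a projective subvariety, and $T_1$ the union of its translates by the monomials of $\Delta$ and by $1$. Take the $n_i$ so large that $T_1\times\ba^1$ lies in the family, and that each monomial of $\widetilde\Delta$ agrees on $T$ with the corresponding monomial of $\Delta$. We get a map $\iota:H_\bullet(T_1)\to H_\bullet(\xx_{\widetilde\gamma})$, such that $\mathrm{sp}\circ\iota$ is induced by the inclusion and $\iota(\Delta\beta)=\widetilde\Delta\,\iota(\beta)$ for $\beta\in H_\bullet(T)$. The same holds for the Levi subgroup. The map $\iota$ commutes with $\Gys^\vee$, because the Gysin maps of the fibers of $T_1\times\ba^1$ form a morphism of constant sheaves on $\ba^1$.

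A class in the kernel of $\Gys^\vee$ comes from a class $\beta\in H_\bullet(T)$ which is already in the kernel for $T$, if $T$ is large enough. Then $\iota(\Delta\beta)=\widetilde\Delta\,\iota(\beta)=0$, and applying $\mathrm{sp}$ gives $\Delta\beta=0$ in $H_\bullet(\xx_\gamma)$. A class $\beta$ in the target of $\Gys^\vee$ is also carried by some $T$. Then $\iota(\Delta\beta)=\widetilde\Delta\,\iota(\beta)=\Gys^\vee(\beta')$ for some $\beta'\in H_\bullet(\xx_{\widetilde\gamma})$, and so $\Delta\beta=\Gys^\vee(\mathrm{sp}\,\beta')$.
\end{proof}

\end{document}
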